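\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}{Corollary}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\GG{\mathbb G}
\def\U{\mathcal U}
\def\T{\mathcal T}
\def\B{\mathcal B}
\def\N{\mathcal N}
\def\X{\mathcal X}
\def\Leb{\operatorname{Leb}}
\def\eps{\varepsilon}

\begin{document}

\title[SRB measures near accessible conservative systems]
{SRB measures near accessible conservative flows and diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an accessible, center bunched, $C^2$ partially hyperbolic diffeomorphism has at most one measure that is both a Gibbs $u$-state and a Gibbs $s$-state, and that this measure is equivalent to volume. It follows that an invariant volume has exponential large deviations and is statistically stable under dissipative perturbations. If volume is also hyperbolic, with a dominated or twisting Oseledets splitting, then every $C^2$-close flow or diffeomorphism has a unique physical measure. It is a hyperbolic SRB measure whose basin has full volume, and for diffeomorphisms it mixes exponentially. The center may have any dimension and exponents of both signs, and nothing is assumed about the other Gibbs $u$-states. For center bunched conservative diffeomorphisms with two-dimensional center, accessibility and nonzero exponents alone imply exponential mixing.
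\end{abstract}

\maketitle

\section{Introduction and main results}

For a uniformly hyperbolic attractor, the work of Sinai, Ruelle and Bowen describes almost every nearby orbit by a single invariant measure. Under partial hyperbolicity, robust descriptions of this kind usually require the center to behave well along \emph{every} strong unstable leaf, or for \emph{every} Gibbs $u$-state. This is the form of the mostly contracting and mostly expanding conditions of \cite{BV,AnV}. It is also the form of the Gibbs sectional expanding condition, under which Mi, You and Zang \cite{MYZ} obtained finitely many physical measures for flows. Such hypotheses are hard to verify, because the set of Gibbs $u$-states is rarely known.

For volume preserving systems there is a purely geometric criterion. Burns and Wilkinson \cite{BW}, following Pugh and Shub \cite{PuS}, proved that accessibility and center bunching imply ergodicity and mixing. Their theorem gives no rate, and it does not apply once a perturbation destroys the invariant volume. In this paper we show that accessibility controls both of these matters.

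Let $M$ be a closed connected manifold of dimension $d$, and let $m$ be a smooth probability volume. A \emph{system} is a $C^2$ diffeomorphism or the flow of a $C^2$ vector field $X$. It is \emph{conservative} if it preserves $m$. We denote a flow and its time one map by the same letter. The flow is called partially hyperbolic, center bunched or accessible when this map is (see \S\ref{ss:ph}). We put $E^0=\RR X$ for a flow and $E^0=\{0\}$ for a diffeomorphism. The \emph{basin} of a measure is the set of points whose time averages converge to it, and the measure is \emph{physical} if its basin has positive volume.

Our starting point is a rigidity theorem. A \emph{Gibbs $su$-state} is an invariant probability measure with absolutely continuous conditional measures along both strong foliations.

\begin{theoremalph}\label{A}
Let $f$ be a $C^2$ partially hyperbolic diffeomorphism which is accessible and center bunched. Then one of the following holds.
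\begin{enumerate}
\item $f$ has exactly one Gibbs $su$-state. It is ergodic and equivalent to $m$.
\item $f$ has no Gibbs $su$-state, and there is $c>0$ such that
$$\limsup_{n\to\infty}\frac1n\log|\det Df^n(x)|\le -c\quad\text{for $m$-almost every $x$.}$$
\end{enumerate}
\end{theoremalph}

For conservative $f$, Theorem \ref{A} recovers the ergodicity proved in \cite{BW} in the accessible case. The new point is that singular measures are excluded. The dichotomy extends a theorem of Gurevich and Oseledets \cite{GO} on Anosov diffeomorphisms.

Write $e_n(x)=\frac1n\sum_{j=0}^{n-1}\delta_{g^j(x)}$ for the empirical measures of a map $g$. The next result makes no assumption on Lyapunov exponents.

\begin{theoremalph}\label{B}
Let $f$ be as in Theorem \ref{A} and conservative. For every weak$^*$ neighborhood $\U$ of $m$ there are $C,c>0$ such that every diffeomorphism $g$ sufficiently $C^2$-close to $f$, conservative or not, satisfies
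$$m\{x:\ e_n(x)\notin\U\}\le Ce^{-cn}\qquad\text{for all }n\ge1.$$
In particular, for $m$-almost every $x$, all limits of $e_n(x)$ lie in $\overline\U$.
\end{theoremalph}

Dolgopyat \cite{D} proved large deviation bounds for systems with a unique Gibbs $u$-state. Crovisier, Yang and Zhang \cite{CYZ} bounded the deviations from the set of all Gibbs $u$-states. Theorem \ref{B} singles out volume, however large that set is.

To obtain physical measures we add a hypothesis on volume alone. We say that $m$ is \emph{hyperbolic} if almost everywhere $TM=E^-\oplus E^0\oplus E^+$, where $E^-$ and $E^+$ are the sums of the Oseledets spaces with negative and positive exponents. This splitting is \emph{dominated} if the induced splitting of $TM/E^0$ extends to a dominated splitting over $M$. In the absence of domination we use the linear holonomies $H_{x,y}:E^c_x\to E^c_y$ along strong unstable leaves, recalled in \S\ref{ss:hol}.

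\begin{definition}\label{d:twist}
The Oseledets splitting is \emph{twisting} if the following holds for $m$-almost every $x$. For every subspace $F$ with $E^0_x\subset F\subset E^c_x$ and $\dim F=\dim E^c-\dim(E^c\cap E^-)$, the set
$$\{y\in W^{uu}(x):\ H_{x,y}F\cap E^-_y=\{0\}\}$$
has positive volume in $W^{uu}(x)$.
\end{definition}

A measure $\mu$ is \emph{exponentially mixing} for $g$ if for every $\alpha\in(0,1)$ there are $C,c>0$ such that all $\alpha$-H\"older functions satisfy
$$\Big|\int\varphi\cdot\psi\circ g^n\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-cn}\|\varphi\|_{C^\alpha}\|\psi\|_{C^\alpha}.$$
Our main result is the following.

\begin{theoremalph}\label{C}
Let $f$ be a conservative partially hyperbolic flow or diffeomorphism of class $C^2$ which is accessible and center bunched. Assume that $m$ is hyperbolic and that its Oseledets splitting is dominated or twisting. Then for every system $g$ of the same kind that is sufficiently $C^2$-close to $f$:
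\begin{enumerate}
\item $g$ has a unique physical measure $\mu_g$, and its basin has full volume;
\item $\mu_g$ is an ergodic hyperbolic SRB measure, and $\mu_g\to m$ as $g\to f$;
\item in the case of diffeomorphisms, $\mu_g$ is exponentially mixing.
\end{enumerate}
\end{theoremalph}

The condition on the splitting is often automatic.

\begin{corollaryalph}\label{c1}
Let $f$ be a conservative, accessible, center bunched $C^2$ system for which $m$ is hyperbolic. The conclusions of Theorem \ref{C} hold in each of the following cases.
\begin{enumerate}[(a)]
\item The exponents of $m$ on $E^c/E^0$ all have the same sign. This includes every such flow with two-dimensional center.
\item The bundle $E^c/E^0$ has dimension two and has no continuous invariant line field.
\end{enumerate}
\end{corollaryalph}

For $f$ itself, invariant line fields cause no difficulty.

\begin{corollaryalph}\label{c2}
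Every conservative, accessible, center bunched $C^2$ diffeomorphism with $\dim E^c\le2$ and nonzero Lyapunov exponents is exponentially mixing with respect to volume.
\end{corollaryalph}

For example, Corollary \ref{c2} applies to the accessible maps in the open set of Berger and Carrasco \cite{BC}. It also applies to the accessible $C^\infty$-small symplectic perturbations of an ergodic non-Anosov automorphism of $\mathbb T^4$, whose exponents are nonzero by Avila and Viana \cite{AV}.

Let us compare Theorem \ref{C} with the closest earlier results. Burns, Dolgopyat and Pesin \cite{BDP} treated conservative perturbations when all center exponents have the same sign. J.~Yang \cite{Ya} studied accessible conservative diffeomorphisms with one-dimensional center and nonzero center exponent, together with their perturbations, through the mostly expanding property. In higher center dimension, Cao and Mi \cite{CM} require the center to split into subbundles on which the exponents of each ergodic Gibbs $u$-state have a definite sign. Carrasco, Obata, Saghin and Yang \cite{COSY} treat two-dimensional centers without domination. They assume that every center direction expands on average along every unstable disc, and they obtain exponential mixing under a further condition on the center Jacobian. Unlike \cite{CM,COSY}, we work near a conservative system. In exchange, our hypotheses on exponents concern only one measure. When volume is not hyperbolic we obtain Theorem \ref{B} but no physical measure for the perturbations; see \cite{TZ} for a result with nearly neutral center.

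The main idea is to read a piece of orbit in both directions. Outside an exponentially small set, its empirical measure is close to a Gibbs $u$-state. If the system almost preserves volume, the endpoint of the piece is also typical, up to a small exponential factor. Reading the orbit backwards then shows that the same empirical measure is close to a Gibbs $s$-state. By Theorem \ref{A} it is close to $m$. We lift this argument to a Grassmann bundle and obtain nonuniform hyperbolicity, with exponential tails, for all nearby systems.

Several ingredients come from earlier work. The comparison of densities along $su$-paths is the strategy of \cite{PuS,BW}; we replace their juliennes by Bowen balls of variable radius. The use of $u$-states and twisting to control exponents follows the theory of linear cocycles \cite{BV2,AV}. The construction of SRB measures from discs at hyperbolic times follows \cite{ABV,CDP}.

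\section{Preliminary}

\subsection{Partially hyperbolic systems and Gibbs states}\label{ss:ph}

A diffeomorphism $f$ is \emph{partially hyperbolic} if there are an invariant splitting $TM=E^{ss}\oplus E^c\oplus E^{uu}$ with $E^{ss},E^{uu}\ne\{0\}$, a Riemannian metric, and continuous functions
$$0<\lambda_s<\gamma_-<\gamma_+<\lambda_u,\qquad \lambda_s<1<\lambda_u,$$
such that unit vectors in the three bundles satisfy
$$\|Df v^s\|<\lambda_s,\qquad \gamma_-<\|Df v^c\|<\gamma_+,\qquad \lambda_u<\|Df v^u\|.$$
We choose the metric so that the bundles are almost orthogonal. The map is \emph{center bunched} if the functions can be chosen with
\begin{equation}\label{bunch}
\lambda_s<\gamma_-/\gamma_+\qquad\text{and}\qquad\gamma_+/\gamma_-<\lambda_u .
\end{equation}
These conditions are $C^1$-open and are preserved by passing to $f^{-1}$. The map is \emph{accessible} if any two points are joined by a finite path whose legs lie in leaves of the strong foliations $W^{ss}$ and $W^{uu}$. A partially hyperbolic flow has no singularity \cite[Section 3]{MYZ}, and $E^0\subset E^c$. We write $E^{cs}=E^{ss}\oplus E^c$ and $E^{cu}=E^c\oplus E^{uu}$.

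A \emph{Gibbs $u$-state} is an invariant probability measure with absolutely continuous conditional measures along $W^{uu}$. A \emph{Gibbs $s$-state} is a Gibbs $u$-state of $f^{-1}$. For $C^2$ maps, the conditional densities in a foliation box of fixed size are bounded above and below by uniform positive constants \cite[\S11.2]{BDV}. The same is true for $m$ along both strong foliations, uniformly in a $C^2$-neighborhood of $f$.

We use these bounds as follows. Let $\mu$ be a Gibbs $u$-state and let $A,A'$ be subsets of such a box. Suppose that every plaque which meets $A$ intersects $A$ in volume at most $v$ and $A'$ in volume at least $v'$. Then
\begin{equation}\label{compare}
\mu(A)/v\le C\mu(A')/v'.
\end{equation}

\subsection{Center holonomies and $u$-states}\label{ss:hol}

Let $f$ be center bunched. By the invariant section theorem \cite{HPS}, the bundles $E^{uu}$ and $E^{cu}$ are uniformly Lipschitz along $W^{uu}$: their graph transforms contract the fibers, while $f$ expands the leaves. Identify $E^c$ with $E^{cu}/E^{uu}$, and this quotient with $E^{cu}\cap(E^{uu})^\perp$. Let $I_{x,y}$ be the orthogonal projection between nearby fibers. For $y\in W^{uu}_{\rm loc}(x)$ set
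$$H_{x,y}=\lim_{n\to\infty}Df^n\circ I_{f^{-n}x,f^{-n}y}\circ Df^{-n}.$$
Consecutive terms differ by at most $Cd(x,y)$ times a product of $n$ values of $\gamma_+/(\gamma_-\lambda_u)$. So the limit exists by \eqref{bunch}, and it is continuous in $(f,x,y)$ for the $C^2$ topology. It satisfies
$$H_{x,y}=I_{x,y}+O(d(x,y)),\qquad H_{y,z}H_{x,y}=H_{x,z},\qquad Df\,H_{x,y}=H_{fx,fy}\,Df,$$
and it extends to whole leaves. It preserves $E^0$, since $X$ is a Lipschitz invariant section. Stable holonomies are defined in the same way.

Let $\GG$ be the Grassmann bundle of subspaces of $TM$ of a fixed dimension, and let $\hat f$ be the map induced by $Df$. The compact set
$$Y_f=\{(x,P)\in\GG:\ E^{uu}_x\oplus E^0_x\subset P\subset E^{cu}_x\}$$
is invariant. The holonomies lift $W^{uu}$ to an invariant lamination of $Y_f$, whose leaves are uniformly Lipschitz graphs over the leaves of $W^{uu}$. After rescaling the metric, unit balls in unstable leaves are small discs. A \emph{unit disc} is the lift of such a ball, endowed with the volume $\Leb$ of the ball.

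A \emph{$u$-state} is an $\hat f$-invariant probability measure on $Y_f$ with absolutely continuous conditional measures on the lifted leaves. It projects to a Gibbs $u$-state. The following facts are proved in \cite{PS} and \cite[\S11.2]{BDV} for Gibbs $u$-states. The proofs use only expansion and bounded distortion along the leaves, so they apply to $u$-states.
\begin{enumerate}[(U1)]
\item Conditional densities on plaques are uniformly bounded above and below. The set of $u$-states is compact and convex.
\item For any unit discs $D_n$, every limit of $\frac1n\sum_{j<n}\hat f^j_*\big(\Leb|_{D_n}/\Leb(D_n)\big)$ is a $u$-state.
\item An invariant probability measure that is absolutely continuous with respect to a $u$-state is a $u$-state.
\end{enumerate}
Let $m_f$ be the probability measure on $Y_f$ which projects to $m$ and is rotation invariant on each fiber. It is bounded by a constant times an average of volumes of unit discs. If the fixed dimension is $\dim E^{cu}$, then $Y_f$ is a copy of $M$ and $m_f=m$.

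\subsection{Pesin blocks and SRB measures}

An \emph{SRB measure} is an invariant probability measure with absolutely continuous conditional measures on Pesin unstable manifolds. For $C^2$ systems this is equivalent to the entropy formula used as the definition in \cite{MYZ}; see \cite{LY}.

Write $\N=TM/E^0$. For a flow, the action of the derivative on $\N$ is the linear Poincar\'e flow. A set $\Lambda$ is a \emph{$(\chi,\eps)$-Pesin block} of $g$ if there are $K$ and an invariant splitting $\N=\N^-\oplus\N^+$ along the orbits of $\Lambda$ such that, for $x\in\Lambda$, $i\in\ZZ$ and $j\ge0$,
\begin{equation}\label{pesin}
\|Dg^j|_{\N^-(g^ix)}\|,\ \|Dg^{-j}|_{\N^+(g^ix)}\|\le Ke^{-\chi j+\eps|i|},\qquad
\angle(\N^-,\N^+)(g^ix)\ge K^{-1}e^{-\eps|i|}.
\end{equation}

For exponential mixing, and only there, we use the symbolic dynamics of Sarig \cite{S} and Ben Ovadia \cite{BO1}.

\begin{proposition}\label{coding}
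Let $g$ be a $C^2$ diffeomorphism and $\chi>0$. There is $\eps>0$ with the following property. For every ergodic SRB measure $\mu$ with no exponent in $[-\chi,\chi]$, there are an irreducible countable Markov shift $(\Sigma,S)$, a H\"older map $\pi:\Sigma\to M$ with $\pi S=g\pi$, and an ergodic measure $\tilde\mu$ of full support with $\pi_*\tilde\mu=\mu$, such that:
\begin{enumerate}
\item the logarithm of the conditional probability of $\omega_0$ given $\omega_1,\omega_2,\dots$ has exponentially decaying variations;
\item the preimage of every $(\chi,\eps)$-Pesin block is contained, up to a $\tilde\mu$-null set, in finitely many cylinders $\{\omega_0=a\}$.
\end{enumerate}
\end{proposition}

Item (1) holds because $\tilde\mu$ is the equilibrium state of the lifted geometric potential, which is H\"older on $\Sigma$; see \cite{BS,BO2}. Item (2) comes from the discreteness and local finiteness of the coding; see Buzzi, Crovisier and Sarig \cite{BCS}. The smallness conditions on $\eps$ in these constructions involve $g$ only through bounds on the derivatives of $g^{\pm1}$. Hence one $\eps$ serves on a $C^2$-neighborhood.

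The following criterion is in the spirit of \cite{BCS}.

\begin{lemma}\label{criterion}
In the setting of Proposition \ref{coding}, assume that $\mu$ is ergodic for every iterate of $g$. Let $\Lambda$ be a $(\chi,\eps)$-Pesin block with $\mu(\Lambda)>0$ and first return time $\tau$. If $\mu(\Lambda\cap\{\tau>n\})$ decays exponentially, then $\mu$ is exponentially mixing.
\end{lemma}

\begin{proof}
By Kac's formula, the set of points that avoid $\Lambda$ for $n$ steps has exponentially small measure. By item (2), the same holds on $\Sigma$ for the sequences that avoid some finite set $\mathcal A$ of symbols.

By item (1), the law of the future, conditioned on a finite word ending with a symbol $b$, is uniformly comparable to its law conditioned on $b$ alone. So the gaps between visits to $\mathcal A$ have uniform exponential tails, conditionally on the past. Fix $a\in\mathcal A$. By irreducibility, after each visit to $\mathcal A$ the symbol $a$ appears within a bounded time with conditional probability bounded below. Therefore the return time to $\{\omega_0=a\}$ has an exponential tail.

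Let $p$ be the period of $\Sigma$. By Young's theorem \cite{Yo}, $S^p$ is exponentially mixing for H\"older functions on each cyclic class. The normalized restriction of $\tilde\mu$ to one class projects to a $g^p$-invariant measure that is absolutely continuous with respect to $\mu$, hence equal to $\mu$. Thus $g^p$ is exponentially mixing, and so is $g$.
\end{proof}

\section{The uniqueness of Gibbs $su$-states}

In this section $f$ is a center bunched $C^2$ diffeomorphism. We compare the masses of small balls at the two ends of a leg.

\begin{proposition}\label{balls}
There are $\eps_0,r_0,C>0$ such that every Gibbs $su$-state $\mu$ satisfies
$$\mu(B(x,r))\le C\mu(B(y,Cr))$$
whenever $r<r_0$ and $y$ lies on $W^{ss}(x)$ or $W^{uu}(x)$ at leaf distance at most $\eps_0$ from $x$.
\end{proposition}

\begin{proof}
By symmetry we may assume that $y\in W^{ss}(x)$. By \eqref{bunch} there is a continuous function $\sigma$ with
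\begin{equation}\label{sigma}
\lambda_s/\gamma_-<\sigma<\min\{1,1/\gamma_+\}.
\end{equation}
For a function $\psi$ put $\psi^{(j)}=\psi(x)\psi(fx)\cdots\psi(f^{j-1}x)$. Take $n$ large and set
$$r=\sigma^{(n)},\qquad \rho_j=r\gamma_+^{(j)}\quad(0\le j\le n).$$
Consecutive values of $\sigma^{(n)}$ have bounded ratio, so it suffices to treat these radii $r$. By \eqref{sigma} there is $\theta<1$ with $\rho_j\le\theta^n$ for all $j$. For $p\in\{x,y\}$ define
$$T(p,K)=\{z:\ d(f^jz,f^jp)\le K\rho_j\ \text{ for }0\le j\le n\}.$$

The inequalities defining partial hyperbolicity are strict. Hence, for $\eps_0$ small and $n$ large, the rates evaluated at $f^jx$ are valid along all the orbits considered below. Let $d_u=\dim E^{uu}$ and $J=|\det Df^n|_{E^{uu}_x}|$. Since $E^{uu}$ is H\"older, the unstable Jacobian of $f^n$ is comparable to $J$ on $T(x,K)\cup T(y,K)$. Put $v=\rho_n^{d_u}/J$.

\smallskip\noindent
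\emph{Step 1: there is $K_1$ with $\mu(B(x,r))/r^{d_u}\le C\mu(T(x,K_1))/v$.}

Take a locally invariant family of $C^1$ plaques tangent to $E^{cs}$ at their centers \cite[Theorem 5.5]{HPS}. An unstable plaque that meets $B(x,r)$ intersects the center stable plaque of $x$ at a point $w$ with $d(w,x)\le Cr$. By local invariance, $d(f^jw,f^jx)\le C\rho_j$ for $j\le n$.

Since $\gamma_+<\lambda_u$, the preimage under $f^n$ of the unstable ball of radius $\rho_n$ around $f^nw$ lies in $T(x,K_1)$ for a uniform $K_1$. This preimage has volume at least $v/C$. The plaque meets $B(x,r)$ in volume at most $Cr^{d_u}$. Now apply \eqref{compare}.

\smallskip\noindent
\emph{Step 2: there is $K_2$ with $\mu(T(x,K_1))\le C\mu(T(y,K_2))$.}

In exponential charts along the orbit of $x$, the map $f$ becomes a sequence of uniformly $C^2$ maps $f_j$ with $f_j(0)=0$. Let $z\in T(x,K_1)$, and let $z'$ be the intersection of $W^{ss}_{\rm loc}(z)$ with the affine plane $y+E^{cu}_x$. Denote by $y_j,z_j,z'_j$ the coordinates of the iterates, and put
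$$\xi_j=z'_j-y_j-z_j.$$
Both $|y_j|$ and $|z'_j-z_j|$ are $O(\eps_0\lambda_s^{(j)})$, and hence so is $|\xi_j|$. Since $f_j$ is $C^2$,
$$|f_j(y_j+z_j)-f_j(y_j)-f_j(z_j)|\le C|y_j|\,|z_j|.$$
It follows that
$$\xi_{j+1}=Df_j(0)\xi_j+O(\eps_0|\xi_j|)+O(\lambda_s^{(j)}\rho_j).$$
Put $\zeta_j=\xi_j/(r\gamma_-^{(j)})$. As $\lambda_s\gamma_+/\gamma_-<1$, we get
$$\zeta_{j+1}=\gamma_-(f^jx)^{-1}Df_j(0)\,\zeta_j+O(\eps_0|\zeta_j|)+O(1).$$

The linear maps in this recursion uniformly contract $E^{ss}$ and uniformly expand $E^c$ and $E^{uu}$. The stable component of $\xi_0$ is that of $-z_0$, so the stable component of $\zeta_0$ is bounded. The vector $\zeta_n$ is bounded because $\lambda_s<\sigma\gamma_-$. Sum the stable component forwards from time $0$, and the other two components backwards from time $n$. This gives
$$\max_j|\zeta_j|\le C+C\eps_0\max_j|\zeta_j|.$$
For $\eps_0$ small we conclude that $|\xi_j|\le C\rho_j$. Therefore $|z'_j-y_j|\le(K_1+C)\rho_j$.

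Since $\lambda_s<\gamma_+$, the strong stable ball of radius $r$ around $z'$ lies in $T(y,K_2)$ for a uniform $K_2$. On the other hand $T(x,K_1)\subset B(x,K_1r)$. The stable version of \eqref{compare} gives the claim.

\smallskip\noindent
\emph{Step 3: $\mu(T(y,K_2))/v\le C\mu(B(y,2K_2r))/r^{d_u}$.}

Take two points of $T(y,K_2)$ in the same unstable plaque. By induction on $j$, their $j$-th iterates lie in a common local unstable leaf, at leaf distance $O(\rho_j)$. So each plaque meets $T(y,K_2)$ in volume at most $Cv$. A plaque that meets this set intersects $B(y,2K_2r)$ in volume at least $r^{d_u}/C$. Apply \eqref{compare} once more.

The three steps together prove the proposition.
\end{proof}

\begin{theorem}\label{unique}
If $f$ is also accessible, then it has at most one Gibbs $su$-state. Such a measure is ergodic and equivalent to $m$.
\end{theorem}

\begin{proof}
Fix a point of $M$. Let $M_\ell$ be the compact set of points joined to it by a path with at most $\ell$ legs, each of length at most $\eps_0$. These sets increase to $M$. Let $\mu$ be a Gibbs $su$-state. By Proposition \ref{balls}, for all small $r$,
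\begin{equation}\label{chain}
\mu(B(x,r))\le C_\ell\,\mu(B(y,C_\ell r))\qquad(x,y\in M_\ell).
\end{equation}
Integrate over $y\in M_\ell$ with respect to $m$. By Fubini's theorem, $m(M_\ell)\,\mu(B(x,r))\le C'_\ell r^d$ for $x\in M_\ell$. Since $m(M_\ell)>0$ for large $\ell$, the measure $\mu$ is absolutely continuous.

Let $h$ be its density. At Lebesgue points $x,y\in M_\ell$ of $h$, inequality \eqref{chain} gives $h(x)\le C''_\ell h(y)$. Hence $h>0$ almost everywhere.

The normalized restriction of $\mu$ to an invariant set of positive measure is again a Gibbs $su$-state, so it is also equivalent to $m$. Thus $\mu$ is ergodic. Two equivalent ergodic measures coincide, which gives uniqueness.
\end{proof}

\section{Large deviations}

\subsection{Estimates along unstable leaves}

In this subsection $f$ is center bunched and $g$ is $C^2$-close to $f$. Measures on $Y_g$ are regarded as measures on $\GG$, and $S_n\varphi=\sum_{j<n}\varphi\circ\hat g^j$. For a single map on $M$, the next estimate is known \cite{D,CYZ}. We need it on $Y_g$, uniformly in $g$.

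\begin{lemma}\label{ld}
Let $\varphi:\GG\to\RR$ be continuous, with $\int\varphi\,d\hat\mu<0$ for every $u$-state $\hat\mu$ of $f$. There are $C,c>0$ such that, for all $g$ close to $f$ and all unit discs $D\subset Y_g$,
$$\Leb\{w\in D:\ S_n\varphi(w)\ge0\}\le Ce^{-cn}.$$
\end{lemma}

\begin{proof}
By (U1), after increasing $\varphi$ slightly we may assume that it is Lipschitz and that its integrals are at most $-2\beta<0$. For the map $f$, put
$$p_N=\sup_D\Leb\{w\in D:\ S_N\varphi(w)>-\beta N\}.$$
We claim that $p_N\to0$. Otherwise, along a subsequence, these sets have volume bounded below. Normalize their volumes and average over $N$ iterates. A limit is an invariant measure for which the integral of $\varphi$ is at least $-\beta$. By (U2) it is bounded by a multiple of a $u$-state, so it is a $u$-state by (U3). This is a contradiction.

For $0<t\le1$, let $Z_n=\sup_D\int_De^{tS_n\varphi}\,d\Leb$, where $D$ ranges over the unit discs of $g$. We have
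$$Z_{N+n}\le C_0Z_NZ_n,$$
with $C_0$ independent of $g,t,N,n$. To see this, cover $\hat g^ND$ by unit discs with bounded overlap. Their preimages lie in the double of $D$, which is covered by a bounded number of unit discs. On each preimage, $S_N\varphi$ and the logarithm of the unstable Jacobian of $g^N$ have bounded oscillation. A change of variables gives the inequality.

Take $t=A/N$. For $g=f$ we have $Z_N\le Ce^{-\beta A}+p_Ne^{A\|\varphi\|_\infty}$. Choose $A$ large, and then $N$ large, so that $C_0Z_N<1/2$. Unit discs vary continuously with $g$, so this inequality persists near $f$. Hence $Z_n\le C2^{-n/N}$, and Markov's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{twosides}
Let $\U^u$ be an open neighborhood of the set of $u$-states of $f$, and let $\U^s$ be an open neighborhood of the set of its Gibbs $s$-states. There are $C,c>0$ such that, for all $g$ close to $f$,
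\begin{align}
m_g\{w\in Y_g:\ e_n(w)\notin\U^u\}&\le Ce^{-cn},\label{forward}\\
m\big(g^n\{x\in M:\ e_n(x)\notin\U^s\}\big)&\le Ce^{-cn}.\label{backward}
\end{align}
\end{lemma}

\begin{proof}
By (U1), the Hahn--Banach theorem and compactness, the complement of $\U^u$ is covered by finitely many sets $\{\nu:\int\varphi\,d\nu>0\}$ with $\varphi$ as in Lemma \ref{ld}. Integrating that lemma over unit discs gives \eqref{forward}.

The measure $e_n(x)$ is also the $n$-th empirical measure of the point $g^{n-1}x$ for $g^{-1}$. So \eqref{backward} follows from \eqref{forward}, applied to $f^{-1}$ on $M$.
\end{proof}

\subsection{Proofs of Theorems \ref{A} and \ref{B}}

Here we use Lemma \ref{twosides} with $Y_f=M$.

\begin{proof}[Proof of Theorem \ref{A}]
If there is a Gibbs $su$-state, apply Theorem \ref{unique}. Otherwise we can take $\U^u$ and $\U^s$ disjoint. Then $M=A_n\cup B_n$, with $m(A_n)\le Ce^{-cn}$ and $m(f^nB_n)\le Ce^{-cn}$. Thus
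$$m\{x:\ |\det Df^n(x)|\ge e^{-cn/2}\}\le Ce^{-cn/2}.$$
The Borel--Cantelli lemma gives the second alternative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The measure $m$ is a Gibbs $su$-state, and it is the only one by Theorem \ref{unique}. By compactness we can choose the neighborhoods so that $\U^u\cap\U^s\subset\U$. Let $c$ be given by Lemma \ref{twosides}. For $g$ close enough to $f$, the Jacobian of $g$ with respect to $m$ is at least $e^{-c/2}$. Then \eqref{backward} gives
\begin{equation}\label{back2}
m\{x:\ e_n(x)\notin\U^s\}\le Ce^{-cn/2}.
\end{equation}
Together with \eqref{forward}, this is the desired estimate. The last assertion follows from the Borel--Cantelli lemma.
\end{proof}

\subsection{Large deviations for tangent planes}

From now on $f$ is conservative, accessible and center bunched, and $m$ is hyperbolic. Put $k=\dim E^+$ and $P^+=E^0\oplus E^+$. Let $\GG$ be the Grassmann bundle of subspaces of dimension $\dim P^+$, and let $\hat m$ be the lift of $m$ to the graph of $P^+$.

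\begin{proposition}\label{planes}
Assume that the Oseledets splitting is dominated or twisting. For every neighborhood $\U$ of $\hat m$ there are $C,c>0$ such that, for all $g$ close to $f$,
\begin{equation}\label{ldplanes}
m_g\{w\in Y_g:\ e_n(w)\notin\U\}\le Ce^{-cn}.
\end{equation}
Moreover, for $m$-almost every $x$ and almost every $k$-dimensional subspace $F\subset T_xM$, we have $e_n(x,F\oplus E^0)\in\U$ for all large $n$.
\end{proposition}

\begin{proof}
Suppose first that the splitting is twisting. We show that a $u$-state $\hat\mu$ of $f$ which projects to $m$ equals $\hat m$. The set $Z=\{(x,P):P\cap E^-_x\ne\{0\}\}$ is invariant. If $\hat\mu(Z)>0$, the normalized restriction of $\hat\mu$ to $Z$ is a $u$-state. By (U1) and invariance, the lifted leaf through almost every point of $Z$ is then contained in $Z$, up to a set of zero volume. This contradicts Definition \ref{d:twist}, so $\hat\mu(Z)=0$. Outside $Z$, the Oseledets theorem gives $d(Df^nP,P^+(f^nx))\to0$. Since $\hat\mu$ is invariant, it equals $\hat m$.

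By Theorem \ref{unique}, $\hat m$ is therefore the only possible $u$-state whose projection is a Gibbs $s$-state. By compactness there are $\U^u$ and $\U^s$ such that every measure in $\U^u$ with projection in $\U^s$ belongs to $\U$. Now \eqref{forward} and \eqref{back2} give \eqref{ldplanes}.

Suppose next that the splitting is dominated. It has a continuation for $g$, which gives a continuous plane field $P^+_g$ close to $P^+$. Fix a small $\beta>0$. Outside a set of exponentially small $m_g$-measure, the angle between $P/E^0$ and the dominated bundle is at least $e^{-\beta n}$. The iterates of such a plane are close to $P^+_g$ after $O(1+\beta n)$ steps. So \eqref{ldplanes} follows from Theorem \ref{B}.

For the last assertion, use the bundles of $g$ to associate with a generic plane $P\supset E^0_x$ the plane
$$P'=E^{uu}_x\oplus\big((P+E^{ss}_x)\cap E^c_x\big).$$
Then $(x,P')\in Y_g$. By domination, the iterates of $P\cap E^{cs}$ approach those of $P'\cap E^c$, and the iterates of a complement of $P\cap E^{cs}$ in $P$ approach $E^{uu}$. Thus $d(Dg^nP,Dg^nP')\to0$. The map $F\mapsto(F\oplus E^0)'$ is a submersion outside a null set, so preimages of null sets are null. It remains to apply \eqref{ldplanes} to a smaller neighborhood and to use the Borel--Cantelli lemma.
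\end{proof}

\begin{lemma}\label{dimtwo}
Suppose that $E^c/E^0$ has dimension two and carries exponents of opposite signs. If the Oseledets splitting is not twisting, then the Oseledets line $L\subset E^c/E^0$ of the negative exponent agrees almost everywhere with a continuous invariant line field.
\end{lemma}

\begin{proof}
The set of points where Definition \ref{d:twist} fails is invariant, so it has full volume. On the unstable leaf of such a point, $L$ agrees almost everywhere with a line field that is invariant under unstable holonomy. Stable holonomies preserve forward exponents, so they also preserve $L$.

We now use a theorem of Avila, Santamaria and Viana \cite[Theorem D]{ASV}. It concerns a continuous bundle with compact metric fiber and with stable and unstable holonomies, over a conservative, accessible, center bunched $C^2$ diffeomorphism. It states that a measurable section which is essentially invariant under both holonomies agrees almost everywhere with a continuous section. Apply it to the projectivization of $E^c/E^0$.
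\end{proof}

\section{The existence and uniqueness of physical measures}

In \S\ref{ss:temp} we turn Proposition \ref{planes} into uniform geometric estimates. In \S\ref{ss:phys} we prove items (1) and (2) of Theorem \ref{C}.

\subsection{Uniform estimates at tempered times}\label{ss:temp}

Choose $\chi>0$ so that the nonzero exponents of $m$ have absolute value greater than $4\chi$. Fix a bounded $C^2$-neighborhood of $f$ on which $\|Dg^{\pm1}\|\le e^{L_0}$. Choose $\eps\in(0,\chi)$ small enough for Pesin's stable manifold theory and for Proposition \ref{coding} on this neighborhood. Then choose $\eta\in(0,1)$ so that
$$\eps_1:=2\eta(L_0+3\chi)<\eps/3.$$

By the Oseledets and Lusin theorems, there are $N\ge1$ and a closed set $\B\subset\GG$ with $\hat m(\B)<\eta/100$ and with the following property. If $g$ is close to $f$, $(x,P)\notin\B$ and $P\supset E^0$, then $Dg^N$ expands $P/E^0$ by at least $e^{3\chi N}$, and has norm at most $e^{-3\chi N}$ on $T_xM/P$.

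Along a $\hat g$-orbit, call a time \emph{bad} if the orbit is in $\B$ at that time. Call an interval of integers \emph{heavy} if the proportion of bad times in it exceeds $\eta$. A time $t$ is \emph{tempered} if it lies in no heavy interval. A time $n\ge0$ is \emph{left tempered} if no interval $[i,n]$ with $0\le i\le n$ is heavy. Let $\T$ be the set of $(x,P)$, with $P\supset E^0$, for which the time $0$ is tempered.

A finite family of intervals has a subfamily with the same union and with overlap at most two. Consequently,
\begin{equation}\label{heavy}
\text{in any finite union of heavy intervals, the proportion of bad times is at least }\eta/2.
\end{equation}
By the ergodic theorem, every invariant measure $\hat\mu$ on the planes containing $E^0$ satisfies
\begin{equation}\label{maximal}
\hat\mu(\T)\ge1-2\hat\mu(\B)/\eta.
\end{equation}

\begin{lemma}\label{geometry}
There are $K,\delta>0$ such that the following holds for all $g$ close to $f$.
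\begin{enumerate}
\item Let $D$ be a $C^2$ disc of dimension $k$, nowhere tangent to $E^0$, and let $A$ be a compact subset of its interior. Let $x\in A$, and let $n$ be left tempered for $(x,T_xD\oplus E^0)$ and large in terms of $D$ and $A$. Then $g^n$ maps a neighborhood of $x$ in $D$ onto a disc of radius $\delta$ around $g^nx$, with volume distortion at most $K$. This disc has curvature at most $K$ and, for flows, angle at least $1/K$ with $E^0$. For $j\le n$, the map $g^{-j}$ contracts it by $Ke^{-\chi j}$.

\item The projection $\Lambda$ of $\T$ to $M$ is a $(2\chi,\eps)$-Pesin block with constant $K$. For $(x,P)\in\T$ we have $P/E^0=\N^+_x$, so we may write $P=P(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(x_j,P_j)$ be the orbit, and let $t$ be the tempered or left tempered time. In the orthogonal splitting $\N=(P_j/E^0)\oplus P_j^\perp$, the derivative has the form
$$\begin{pmatrix}A_j&B_j\\0&C_j\end{pmatrix}.$$
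If $[i,j]$ contains $b$ bad times, then some residue class modulo $N$ contains at most $b/N$ of them. Cut $[i,j]$ into blocks of length $N$ that start in this class. This gives
$$\|(A_{j-1}\cdots A_i)^{-1}\|,\ \|C_{j-1}\cdots C_i\|\le Ce^{-3\chi(j-i)+(L_0+3\chi)b}\le C'e^{-(3\chi-\eps_1)(j-i)+\eps_1|i-t|}.$$
In case (1) we only consider $0\le i\le j\le n$. Define
$$\Gamma_i=-\sum_{j\ge i}(A_j\cdots A_i)^{-1}B_jC_{j-1}\cdots C_i,$$
where in case (1) the sum stops at $j=n-1$. Then $A_i\Gamma_i+B_i=\Gamma_{i+1}C_i$ and $\|\Gamma_i\|\le Ce^{2\eps_1|i-t|}$. So the graphs $\N^-_i$ of the maps $\Gamma_i$ are invariant. Together with $\N^+_i=P_i/E^0$, they satisfy \eqref{pesin}, centered at time $t$, with rate $2\chi$ and a uniform constant. This proves (2).

Item (1) is now the graph transform in Lyapunov charts along the finite orbit; see \cite[Chapter 7]{BP} or \cite{CP}. The chart at time $i$ has radius of order $e^{-C\eps(n-i)}$, where $C$ is absolute. The disc $D$ is tangent to $\N^+_0$, so it is an admissible graph in the first chart once $n$ is large. For flows, one applies this to the Poincar\'e maps between normal sections. The resulting disc differs from $g^nD$ by a flow time. The first two derivatives of this time are bounded by a geometric series, because of the backward contraction.
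\end{proof}

We shall use the following standard consequences of item (2); see \cite[Chapters 7 and 8]{BP}. Each $x\in\Lambda$ has a local stable manifold $W(x)$ of codimension $k$, which for flows is the weak stable manifold. These manifolds have uniform size and are uniformly $C^1$. They are uniformly transverse to the $k$-dimensional discs of bounded geometry whose tangent planes, modulo $E^0$, are close to $P(x)$. The holonomy between two such discs is absolutely continuous, with Jacobian bounded above and below.

\subsection{Proof of Theorem \ref{C}, items (1) and (2)}\label{ss:phys}

Take $0<\delta_2\ll\delta_1\ll\delta$. Choose finitely many disjoint open sets $Q\subset\GG$, called \emph{cells}, of diameter less than $\delta_2$. We require that each has positive $\hat m$-measure and $\hat m$-null boundary, and that their union has full $\hat m$-measure.

For each cell choose $(x_Q,P_Q)\in Q\cap Y_f$. In the exponential chart at $x_Q$, project orthogonally onto $\RR^k$ along $P_Q^\perp\oplus E^0$. Let $V\subset\RR^k$ be the ball of radius $\delta_1$. If a disc given by Lemma \ref{geometry}(1) has $\hat g^n(x,T_xD\oplus E^0)\in Q$, then it contains a graph over $V$ passing through $g^nx$. These graphs have bounded $C^2$ norm, so their closure $\X_Q$ in the $C^1$ topology is compact. By the choice of $\delta_1$ and $\delta_2$, if $(z,P(z))\in\T\cap\overline Q$, then $W(z)$ crosses every graph of $\X_Q$ uniformly transversally.

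Choose a compact convex neighborhood $\U$ of $\hat m$ such that every $\nu\in\U$ satisfies
\begin{equation}\label{Uchoice}
\nu(\B)<\eta/100,\qquad \nu\Big(\bigcup Q\Big)>0.99,\qquad \nu(\overline Q)<1.1\,\hat m(Q)\ \text{ for all }Q.
\end{equation}
Let $g$ be so close to $f$ that Proposition \ref{planes} applies to $\U$.

\begin{proposition}\label{meet}
Let $A_1,A_2\subset M$ have positive volume. Then some point of $A_1$ and some point of $A_2$ lie in the basin of the same ergodic measure of $g$.
\end{proposition}

\begin{proof}
We first work with one set $A_i$. By Proposition \ref{planes} and Fubini's theorem in a chart, there is an affine $k$-dimensional disc $D$, nowhere tangent to $E^0$, with the following property. Its interior contains a compact set $A\subset A_i$ of positive volume in $D$ such that
$$e_n(x,T_xD\oplus E^0)\in\U\qquad\text{for all }x\in A\text{ and }n\ge n_0.$$
Average these measures over $A$. Along a subsequence, the averages converge to an invariant measure $\hat\mu\in\U$. By \eqref{maximal}, $\hat\mu(\T)\ge0.98$.

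\smallskip\noindent
\emph{Graphs almost filled by $A$.} Fix a cell $Q$ and a large time $j$. Consider the points $x\in A$ for which $j$ is left tempered and the lifted orbit is in $Q$ at time $j$. Each of them lies in a subset of $D$ which $g^j$ maps onto a graph of $\X_Q$. Call these subsets the \emph{pieces} of time $j$. Two such pieces are equal or disjoint, since both are mapped diffeomorphically onto $V$ by the same map.

The diameters of the pieces tend to zero, and $A$ is compact. So the union of the pieces of time $j$ meets $D\setminus A$ in volume at most $\beta_j^2$, for some positive sequence $\beta_j\to0$. Call a piece \emph{full} if the proportion of $A$ in it is at least $1-\beta_j$. The other pieces have total volume at most $\beta_j$. By bounded distortion, $g^jA$ has proportion $1-O(\beta_j)$ in the image of a full piece.

\smallskip\noindent
\emph{Passing to the limit.} To a point $x$ as above that lies in a full piece, associate its graph and the projection of $g^jx$ to $V$. Push forward the normalized volume of $A$ by this map, sum over $\sqrt n\le j<n$, and divide by $n$. We obtain a measure $\rho_n^Q$ on $\X_Q\times\overline V$. By bounded distortion, $\rho_n^Q\le\vartheta_n^Q\times\Leb$, where $\vartheta_n^Q$ has bounded mass and is carried by images of full pieces. Along a further subsequence,
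\begin{equation}\label{acdiscs}
\rho^Q_n\longrightarrow\rho^Q\le\vartheta^Q\times\Leb,\qquad\text{where }\vartheta^Q=\lim\vartheta^Q_n.
\end{equation}
Every graph in the support of $\vartheta^Q$ is a limit of images of full pieces whose times tend to infinity.

Map a pair in $\X_Q\times\overline V$ to the corresponding point of the graph, together with the sum of its tangent plane and $E^0$. Let $\hat\mu^Q$ be the image of $\rho^Q$. It is supported in $\overline Q$, and $\sum_Q\hat\mu^Q\le\hat\mu$. By \eqref{heavy} and \eqref{Uchoice}, at most $n/50$ of the times in $[0,n)$ fail to be left tempered. So $\sum_Q\hat\mu^Q$ has mass at least $0.97$, and it gives mass at least $0.95$ to $\T$.

Call $Q$ \emph{useful} for $A_i$ if $\hat\mu^Q(\T)>0$. By \eqref{Uchoice}, the useful cells have total $\hat m$-measure at least $0.95/1.1>1/2$.

\smallskip\noindent
\emph{Joining the two sets.} Some cell $Q$ is therefore useful for both $A_1$ and $A_2$. Consider the measures constructed from $A_1$. Almost every point for the projection of $\hat\mu$ lies in the basin of an ergodic measure. For flows, this is seen by averaging the projection over a unit time. By \eqref{acdiscs}, some graph of $\X_Q$ contains a set $\Delta$ of positive volume consisting of such points $z$, all with $(z,P(z))\in\T\cap\overline Q$.

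For $i=1,2$ there are graphs in $\X_Q$ in which an iterate of $A_i$ has proportion arbitrarily close to one. The stable holonomies from $\Delta$ to these graphs have Jacobian bounded below. Hence, for some $z\in\Delta$, the manifold $W(z)$ meets an iterate of $A_1$ and an iterate of $A_2$. The two intersection points have the same time averages as $z$.
\end{proof}

We now finish the proof of items (1) and (2). Let $R$ be the set of points that lie in the basin of no ergodic measure. Proposition \ref{meet} with $A_1=A_2=R$ shows that $m(R)=0$. So the limit of the time averages is defined almost everywhere. It is almost everywhere constant, since otherwise two disjoint sets of values would have preimages of positive volume, contrary to Proposition \ref{meet}. Call this ergodic limit $\mu_g$. Its basin has full volume, which proves (1). Theorem \ref{B} gives $\mu_g\to m$.

Repeat the construction above with $A$ inside the basin of $\mu_g$. We obtain an invariant measure $\hat\mu\in\U$ that projects to $\mu_g$; for flows, the projection is first averaged over a unit time. Since $\hat\mu(\T)>0$, the measure $\mu_g$ is hyperbolic and has exactly $k$ positive exponents.

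The graphs in the support of $\vartheta^Q$ are contracted exponentially by all backward iterates. So they are open subsets of Pesin unstable manifolds. By \eqref{acdiscs}, a nonzero part of $\mu_g$ is an integral of absolutely continuous measures on such manifolds. The unstable conditional measures of an ergodic measure are either almost all absolutely continuous or almost all singular. Hence $\mu_g$ is an SRB measure, and (2) is proved.\qed

\section{Exponential mixing}

\subsection{Proof of Theorem \ref{C}, item (3)}

Here $f$ and $g$ are diffeomorphisms. We verify the two hypotheses of Lemma \ref{criterion} for the block $\Lambda$ of Lemma \ref{geometry}. It has positive $\mu_g$-measure, and the exponents of $\mu_g$ have absolute value at least $2\chi$.

\begin{lemma}\label{tail}
The first return time $\tau$ to $\Lambda$ satisfies $\mu_g(\Lambda\cap\{\tau>n\})\le Ce^{-cn}$.
\end{lemma}

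\begin{proof}
Put
$$\Lambda_\ell=\{x\in\Lambda:\ e_\ell(x,P(x))(\B)\ge\eta/4\}.$$
Let $x\in\Lambda$ with $\tau(x)>n$. Each of the times $1,\dots,n$ lies in a heavy interval. None of these intervals contains $0$, because the time $0$ is tempered. Their union is thus an interval $[1,\ell-1]$ with $\ell>n$. By \eqref{heavy},
\begin{equation}\label{tailset}
\Lambda\cap\{\tau>n\}\subset\bigcup_{\ell>n}\Lambda_\ell.
\end{equation}
It remains to show that $\mu_g(\Lambda_\ell)$ decays exponentially.

On the local unstable manifolds of points of $\Lambda$, the conditional densities of $\mu_g$ are uniformly bounded \cite[Corollary 6.1.4]{LY}. So it suffices to bound the volume $v$ of $\Lambda_\ell$ in such a manifold $D$, uniformly in $D$.

Fix a small $\delta_3>0$. Let $\Omega$ be the set of $(y,P')\in Y_g$ for which there is $x\in D\cap\Lambda_\ell$ with $y\in W(x)$ and with $(y,P')$ within $\delta_3$ of $(x,P(x))$. The plane $P(x)$ consists of the vectors that are contracted in the past, so $(x,P(x))\in Y_g$. By absolute continuity, with $D$ moved through a smooth family of transversals, we get $m_g(\Omega)\ge v/C$.

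The plane $P'$ lies in the unstable cone of the Lyapunov chart at $x$. Therefore the $\hat g$-orbits of $(y,P')$ and $(x,P(x))$ approach each other at a uniform exponential rate. By \eqref{Uchoice}, the compact sets $\U$ and $\{\nu:\nu(\B)\ge\eta/4\}$ are disjoint. Hence $e_\ell(y,P')\notin\U$ on $\Omega$ for all large $\ell$. Now \eqref{ldplanes} gives $v\le Ce^{-c\ell}$.
\end{proof}

\begin{lemma}\label{aperiodic}
If $g$ is close enough to $f$, then $\mu_g$ is ergodic for every iterate of $g$.
\end{lemma}

\begin{proof}
By \cite{BW}, $(f,m)$ is mixing, and hence so is $(\hat f,\hat m)$. Choose $q$ such that
$$\hat m(Q\cap\hat f^{-i}Q')<1.1\,\hat m(Q)\,\hat m(Q')$$
for all cells $Q,Q'$ and for $i=q,q+1$. The cells have null boundary. After shrinking $\U$ and the neighborhood of $f$, the same inequality therefore holds for $\hat g$ and for every measure in $\U$, with $1.2$ in place of $1.1$.

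Let $\hat\mu\in\U$ be an invariant lift of $\mu_g$. Call $(Q,Q')$ an \emph{$i$-pair} if
$$\hat\mu\big(\T\cap Q\cap\hat g^{-i}(\T\cap Q')\big)>0.$$
By \eqref{maximal} and \eqref{Uchoice}, these sets have total measure at least $0.94$. So for $i=q,q+1$, the $i$-pairs have total weight at least $0.94/1.2>1/2$ for $\hat m\times\hat m$. Thus some pair $(Q,Q')$ is both a $q$-pair and a $(q+1)$-pair.

Suppose that some iterate of $g$ is not ergodic. Then there are $p>1$ and a measurable function $h:M\to\ZZ/p\ZZ$ with $h\circ g=h+1$ almost everywhere. This function is $g^p$-invariant. The local stable and unstable manifolds of any two points in the projection of $\T\cap Q$ cross. By the Hopf argument for hyperbolic SRB measures, $h$ is almost everywhere equal to a constant $h_Q$ on this projection. Then $h_{Q'}-h_Q$ equals both $q$ and $q+1$ modulo $p$, which is impossible.
\end{proof}

Lemmas \ref{criterion}, \ref{tail} and \ref{aperiodic} give item (3). This completes the proof of Theorem \ref{C}.\qed

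\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{c1}]
In case (a), the only subspace $F$ allowed in Definition \ref{d:twist} is $E^c$ if the exponents are positive, and $E^0$ if they are negative. It is invariant under holonomy and meets $E^-$ trivially, so the splitting is twisting. In case (b), either (a) applies or the splitting is twisting by Lemma \ref{dimtwo}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
If the splitting is twisting, apply Theorem \ref{C} with $g=f$; by ergodicity, $\mu_f=m$.

Otherwise the center exponents have opposite signs, and $E^-$ is continuous by Lemma \ref{dimtwo}. Exponential mixing is unchanged by passing to $f^{-1}$, so we may assume that $P^+=E^+$ is continuous. Define $\T$ and $\Lambda$ for $g=f$ as in \S\ref{ss:temp}. By \eqref{maximal}, $m(\Lambda)>0$, and $P(x)=P^+(x)$ for almost every $x\in\Lambda$.

Since $P^+$ is continuous, Theorem \ref{B} gives $m(\Lambda_\ell)\le Ce^{-c\ell}$. By \eqref{tailset}, the return time to $\Lambda$ has an exponential tail. Every iterate of $f$ is ergodic by Theorem \ref{A}, so Lemma \ref{criterion} applies.
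\end{proof}

\end{document}
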